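\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemm}[defi]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newenvironment{lproof}{\emph{Proof of Lemma.}}{\qed\par\medskip}

\newcommand{\onab}{\overrightarrow{\nabla}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Tractor Holonomy and Essential Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
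\maketitle

\begin{abstract}
This paper proves a theorem of Ferrand--Obata type for parabolic geometries of arbitrary rank. Consider a real-analytic parabolic geometry on a closed manifold with finite fundamental group, which is neither flat nor locally a correspondence space. Either its automorphism group preserves a volume density, or its Tractor holonomy reduces to a proper parabolic subalgebra and the universal cover carries a foliation without singular points. For such manifolds, the conformal Lichnerowicz conjecture therefore holds in every signature when the holonomy is irreducible, and so does its projective analogue for arbitrary connections. The Lorentzian case recovers the theorem of Melnick and Pecastaing.
\end{abstract}

\section{Introduction}

Two groups are attached to a conformal or projective manifold: its group of automorphisms, and the holonomy group of its Cartan connection. The purpose of this paper is to show that the second controls the first.

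On the holonomy side, S.~Armstrong \cite{Arm1}, \cite{Arm2} described the geometric meaning of the reductions of the projective Tractor connection and listed the irreducible holonomy algebras. A preserved subbundle gives a foliation with Ricci-flat leaves, defined away from a singular set. A.~\v Cap, A.R.~Gover and M.~Hammerl \cite{CGH} then developed holonomy reductions for all Cartan geometries.

On the side of automorphisms, the basic question is that of Lichnerowicz: must the automorphism group of a closed, curved geometry preserve a scale? For Riemannian conformal structures it must, by the theorem of J.~Ferrand and M.~Obata \cite{Fer}, \cite{Oba}. R.~Schoen \cite{Sch} extended this to strictly pseudoconvex CR structures, and C.~Frances \cite{Fr1} to regular parabolic geometries of real rank one. In higher rank the answer is negative. Frances \cite{Fr3} found analytic counterexamples in every conformal signature $(p,q)$ with $p,q\geq2$, and there are others in \cite{CCM} and \cite{Eri}.

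The positive results in higher rank have mostly required a large group \cite{BFM}, a special kind of fixed point \cite{NO}, \cite{CM}, or a Riemannian metric in the projective class \cite{Mat}; see the survey \cite{MelS}. The result closest to ours is that of K.~Melnick and V.~Pecastaing \cite{MP}. With no assumption on the group, they proved the conjecture for closed analytic Lorentzian manifolds with finite fundamental group.

We keep their hypotheses on the manifold and allow any parabolic geometry, normal or not. One non-degeneracy condition is needed, which we call \emph{minimality} (Definition \ref{def:min}). For conformal, projective, CR and quaternionic structures it says only that the geometry is not flat. Write $\cA$ for the adjoint Tractor bundle, which projects onto the tangent bundle $T$.

\begin{theo}\label{main}
Let $M$ be a closed connected manifold with finite fundamental group, carrying a minimal real-analytic parabolic geometry. Suppose that its automorphism group preserves no positive analytic density. Then over the universal cover there is a parallel bundle $\mathcal Q\subset\cA$ of proper parabolic subalgebras such that:
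\begin{enumerate}
\item $\mathcal Q$ projects onto $T$ at every point;
\item the nilradicals of $\mathcal Q$ project onto the tangent bundle of an analytic foliation, without singular points, of dimension at least one and codimension at least two.
\end{enumerate}
In particular, if the holonomy algebra lies in no proper parabolic subalgebra, then the automorphism group preserves a positive analytic density.
\end{theo}

Table \ref{tab} shows what the reduction means for the classical geometries. In its first three rows the holonomy algebra preserves a non-zero subspace of the standard representation, and in the last three a totally null one. The dimensions of these subspaces are taken over $\R$, $\mathbb C$ or $\mathbb H$ as appropriate.

\begin{table}[htbp]
\begin{center}
\small
\begin{tabular}{|c|c|c|c|}
\hline\hline
Geometry & algebra $\g$ & preserved subspace & codim.\ of foliation\\
\hline\hline
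projective & $\mathfrak{sl}(k,\R)$ & codimension $r+1\geq3$ & $r$\\ \hline
c-projective & $\mathfrak{sl}(k,\mathbb C)$ & codimension $r+1\geq2$ & $2r$\\ \hline
almost quaternionic & $\mathfrak{sl}(k,\mathbb H)$ & codimension $r+1\geq2$ & $4r$\\ \hline
conformal & $\mathfrak{so}(p+1,q+1)$ & null, dimension $r+1\geq3$ & $r$\\ \hline
CR & $\mathfrak{su}(p+1,q+1)$ & null, dimension $r+1\geq2$ & $2r$\\ \hline
quaternionic contact & $\mathfrak{sp}(p+1,q+1)$ & null, dimension $r+1\geq2$ & $4r$\\ \hline
\end{tabular}
\end{center}
\caption{Holonomy reductions forced by essential automorphisms}
\label{tab}
\end{table}

The two main cases are worth stating separately.

\begin{cor}\label{cor:conf}
Let $(M,[g])$ be a closed analytic conformal manifold of dimension at least three, of any signature, with finite fundamental group. If its conformal group preserves no metric in $[g]$, then either $M$ is conformally flat or the conformal holonomy algebra preserves a totally null subspace of dimension at least three.
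\end{cor}

\begin{cor}\label{cor:proj}
Let $M$ be a closed analytic projective manifold with finite fundamental group and irreducible Tractor holonomy algebra. Then the projective class contains a connection, with a parallel density, that is invariant under all projective transformations.
\end{cor}

The proof begins as in \cite{MP}. It uses M.~Gromov's description of orbits \cite{Gro} and G.~D'Ambra's reduction to an abelian group $B$ \cite{DA}. Reading the degeneration of automorphisms from a divergent sequence in the structure group is a method of Frances \cite{Fr1}, \cite{Fr2}. The use of Haefliger's theorem on a dynamically defined foliation goes back to A.~Zeghib \cite{Zeg}.

The new step is to replace the sequence by a subanalytic path in $B$. The development of such a path stays in the algebra generated by the Tractors of the infinitesimal automorphisms at one point, an analogue of the algebra studied by B.~Kostant \cite{Kos}. Because $B$ is abelian, the development acts boundedly on this algebra. That produces a weight filtration directly, with no classification of the possible dynamics, and this is why the rank plays no role.

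Section \ref{sec:cartan} constructs some invariant sections from the curvature. Section \ref{sec:volume} finds the path and Section \ref{sec:weight} the filtration. Section \ref{sec:hol} proves Theorem \ref{main}, and Section \ref{sec:classical} derives the table and the corollaries and gives an example.

\subsection{Essential automorphisms}

\begin{defi}
A group of automorphisms of an analytic parabolic geometry is essential if it preserves no positive analytic density.
\end{defi}

A positive density is the same thing as a metric in a conformal class, and it determines a unique connection in a projective class \cite{Arm1}. In general it determines an exact Weyl structure \cite{CS}, \cite{Alt}. A projective group is often called essential when it preserves no connection in the class. Such a group is also essential in our sense, so Theorem \ref{main} applies under either definition.

An invariant density on the universal cover descends to an invariant density on $M$, since deck transformations are automorphisms and automorphisms of $M$ lift. \emph{From now on $M$ is therefore closed, connected and simply connected, of dimension $n$, and the geometry is analytic.}

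\section{Cartan and Tractor Connections}\label{sec:cartan}

Our reference is \cite{CS}. Let $\g=\g_-\oplus\g_0\oplus\p_+$ be real semisimple, with $\p=\g_0\oplus\p_+$ parabolic and containing no non-zero ideal of $\g$. The geometry is a principal $P$-bundle $\pi:\cG\to M$ with a Cartan connection $\omega$.

Dividing $\cG$ by the kernel of the adjoint action of $P$ does not change the holonomy algebra, and automorphisms descend to the quotient. So we take $P$ to be an open subgroup of the normaliser of $\p$ in $\Aut(\g)$, and $G=\mathrm{Int}(\g)P$. All modules below are obtained from $\g$ by tensor operations, submodules and quotients.

The automorphism group $A$ is a Lie group. It acts analytically, freely and properly on $\cG$ \cite{Kob}.

\subsection{The Tractor connection}

For a $P$-module $F$, a \emph{section of $F$} will mean a function $f:\cG\to F$ with $f(up)=p^{-1}f(u)$. Let $D_\xi$ be differentiation along $\omega^{-1}(\xi)$. Then $Df$ is a section of $\g^*\otimes F$. The curvature is the section $\kappa$ of $\wedge^2\g^*\otimes\g$ given by $d\omega+\frac12[\omega,\omega]$. It satisfies
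\[
[D_\xi,D_\eta]=D_{[\xi,\eta]-\kappa(\xi,\eta)},\qquad \kappa(\p,\cdot)=0 .
\]
On sections of a $G$-module $\W$ the Tractor connection is
\[
\onab_\xi f=D_\xi f+\xi\cdot f .
\]
This vanishes for $\xi\in\p$. The \emph{development} of a path $u(t)$ in $\cG$ is the path $l(t)$ in $G$ with $l(0)=1$ and $l^{-1}\dot l=\omega(\dot u)$. A section is parallel along the path when $l(t)f(u(t))$ is constant.

A vector field $X$ on $\cG$ preserves $\omega$ if and only if $s_X=\omega(X)$ satisfies
\begin{equation}\label{killing}
\onab_\xi s_X=\kappa(\xi,s_X).
\end{equation}
So infinitesimal automorphisms are the parallel sections of an analytic linear connection on $\cA$ \cite{Cap2}.

For an analytic linear connection on a simply connected manifold, the holonomy group equals the local holonomy group \cite[Ch.~II, \S10]{KN}. Hence local parallel sections and subbundles extend to all of $M$, and so do local infinitesimal automorphisms.

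Fix a component of $\cG$, and let $\p'$ be the set of $\xi\in\g$ for which $\kappa(\xi,\cdot)$ vanishes identically on it. Equivalently, $[D_\xi,D_\eta]=D_{[\xi,\eta]}$ for all $\eta$. By the Jacobi identity $\p'$ is a subalgebra, and it contains $\p$.

\begin{defi}[Minimal geometry]\label{def:min}
The geometry is minimal if $\p'=\p$.
\end{defi}

By equivariance this does not depend on the component. If $\g$ is simple and $\p$ is maximal, every non-flat geometry is minimal. In general, minimality excludes the flat geometries and those that are locally correspondence spaces \cite{Cap1}.

\subsection{Invariant sections of negative weight}

Let $e$ span the line $\wedge^n(\g/\p)^*\subset\wedge^n\g^*$, and let $V$ be the $G$-submodule it generates. The stabiliser of this line in $\g$ is $\p$, and $p\cdot e=\chi(p)e$ with
\[
\chi(p)=\det\nolimits_{\g/\p}(\Ad p)^{-1}.
\]
For an integer $w$ put $F[w]=F\otimes\chi^{-w}$. Sections of $\R[-1]$ are $n$-forms on $M$, and the constant function $e$ is an $A$-invariant section of $V[1]$.

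Minimality is used only through the following result.

\begin{prop}\label{prop:tau}
If the geometry is minimal, there are a $G$-module $\W$, an integer $a>0$, and $A$-invariant analytic sections $\tau_j$ of $\big((V^*)^{\otimes j}\otimes\W\big)[-a-j]$, for $j\geq0$, such that $\tau_0$ is nowhere zero and
\[
\langle e^{\otimes j},\tau_j\rangle=\tau_0 .
\]
\end{prop}

The proof has two stages.

\begin{lemm}\label{lem:sigma}
For some $G$-module $\W_0$ there is a nowhere zero, $A$-invariant, analytic section $\sigma$ of $\W_0[-1]$.
\end{lemm}
\begin{lproof}
Each $D^j\kappa$ is an invariant section of the $G$-module $(\g^*)^{\otimes j}\otimes\wedge^2\g^*\otimes\g$. It vanishes when an element $\eta\in\p$ is put in a slot of $\wedge^2\g^*$. Therefore
\[
(\onab_\xi D^j\kappa)(\ldots;\eta,\zeta)=-(D^j\kappa)(\ldots;[\xi,\eta],\zeta).
\]
Suppose $\onab_\xi D^j\kappa$ vanishes at $u\in\cG$ for all $j$. Then all derivatives of $\kappa([\xi,\eta],\cdot)$ vanish at $u$. By analyticity and minimality $[\xi,\p]\subset\p$, so $\xi\in\p$.

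By compactness of $M$ there is thus a $j$ such that $f=(\kappa,D\kappa,\ldots,D^j\kappa)$ has $\onab f$ injective on every tangent space. Take $\sigma=\wedge^n\onab f$.
\end{lproof}

The second stage is a version of Thomas's $D$-operator \cite{BEG}. We obtain it from the curved Casimir operator of \v Cap and Sou\v cek \cite{CSo}, coupled to $\onab$.

\begin{lemm}\label{lem:D}
There is a $w_0$ with the following property. For each $w\leq w_0$ and each $G$-module $\W$ there is an $A$-equivariant analytic differential operator $\mathbb D$, from sections of $\W[w]$ to sections of $(V^*\otimes\W)[w-1]$, with $\langle e,\mathbb Df\rangle=f$.
\end{lemm}
\begin{lproof}
Let $F$ be a $P$-module. On functions with values in $F\otimes\W$ put $\nabla_\xi=D_\xi+1\otimes\xi$. For $\eta\in\p$ we have $[\nabla_\eta,\nabla_\xi]=\nabla_{[\eta,\xi]}$, and on sections $\nabla_\eta=-\eta\otimes1$.

Let $C$ be the contraction of $\nabla_\xi\nabla_\zeta$ with the Killing form. It maps sections to sections and commutes with homomorphisms of $F$. Take dual bases $\xi_i,\eta_i$ of $\g_-,\p_+$ and dual bases $\zeta_i,\zeta^i$ of $\g_0$. With $\zeta=\sum[\eta_i,\xi_i]\in\g_0$,
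\[
C=2\sum\nabla_{\xi_i}\nabla_{\eta_i}+\nabla_{\zeta}+\sum\nabla_{\zeta_i}\nabla_{\zeta^i}.
\]
If $\p_+$ acts trivially on $F$, then $C$ is the endomorphism $C_F=-\zeta+\sum\zeta^i\zeta_i$ of $F$. Let $h_\chi\in\g_0$ be Killing dual to $d\chi$. Then
\begin{equation}\label{casimir}
C_{F[w-1]}=C_F+2(1-w)h_\chi+c(w),
\end{equation}
where the scalar $c(w)$ does not depend on $F$.

The character $d\chi$ is the sum of the roots of $\p_+$, and has positive inner product with each of them. So $\ad h_\chi$ has negative eigenvalues on $\g_-$. Since $V$ is generated from $e$ by $\g_-$, the eigenvalue of $h_\chi$ on the line $V^*/e^\perp$ does not occur in $e^\perp$.

Filter $e^\perp$ by $P$-submodules, with $\p_+$ trivial on the quotients. By (\ref{casimir}), for all sufficiently negative $w$, the scalar $c_0$ by which $C$ acts for $F=(V^*/e^\perp)[w-1]$ is not an eigenvalue of $C_F$ for any of the quotients of $e^\perp[w-1]$. A multiple $\psi$ of the product of their characteristic polynomials then has $\psi(c_0)=1$, and $\psi(C)$ kills all sections of $e^\perp[w-1]\otimes\W$.

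Contraction with $e$ identifies $(V^*/e^\perp)[w-1]$ with $\R[w]$. Lift $f$ locally to a section $\tilde f$ of $V^*[w-1]\otimes\W$ and put $\mathbb Df=\psi(C)\tilde f$. This is independent of the lift, and projects to $f$.
\end{lproof}

Proposition \ref{prop:tau} follows on taking $a\geq-w_0$, $\tau_0=\sigma^{\otimes a}$ and $\tau_j=\mathbb D^j\tau_0$.

\section{Essential groups: collapsing paths}\label{sec:volume}

Fix a positive analytic density $\nu$ on $M$, and define the Jacobian of $h\in A$ by $h^*\nu=J(h,\cdot)\,\nu$. Lengths and norms refer to any Riemannian metric on $M$. This section proves the following.

\begin{theo}\label{thm:path}
If $A$ is essential, there are a connected abelian subgroup $B\subset A$, a point $x\in M$ and a piecewise $C^1$ path $b:[0,\infty)\to B$ with $b(0)=1$, such that:
\begin{enumerate}
\item the curve $b(t)x$ has finite length;
\item $J(b(t),x)\to0$;
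\item for large $t$ we have $d_xb(t)=\Theta(t)N(t)$, where $\Theta(t):T_x\to T_{b(t)x}$ is bounded and $N(t)$ lies in a fixed unipotent subgroup of $GL(T_x)$.
\end{enumerate}
\end{theo}

\subsection{Orbits and invariant densities}

We use the o-minimal structure $\R_{\rm an}$ \cite{vdD}, \cite{vdDM}, so \emph{definable} means globally subanalytic. Cover $M$ by finitely many compact coordinate boxes, with an analytic section of $\cG$ near each. This presents $\cG$ as a finite union of sets $\mathrm{box}\times P$. The group $P$ is semialgebraic, so analytic sections of our modules are definable functions on $\cG$.

Let $H\subset A$ be the subgroup fixing finitely many given infinitesimal automorphisms $X_i$, possibly none. Let $H^0$ be its identity component. The next lemma is essentially Gromov's \cite[\S3.5]{Gro}; see also \cite{MelF}. We recall the argument in order to record definability.

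\begin{lemm}\label{lem:orbits}
The group $H$ has finitely many components. There is an $H$-invariant definable open set $M^*\subset M$ of full measure such that:
\begin{enumerate}
\item the set $\{(u,hu):\pi(u)\in M^*,\ h\in H^0\}$ is definable;
\item for $x\in M^*$, the orbit $H^0x$ is locally closed and the stabiliser of $x$ in $H^0$ has finitely many components.
\end{enumerate}
\end{lemm}
\begin{lproof}
Let $\Phi_j$ be the function on $\cG$ formed by $\kappa$, the $s_{X_i}$, and their $D$-derivatives up to order $j$. Choose $j$ so that the maximal rank of $\Phi_j$ is as large as possible. Let $\cG^*$ be the set where $\Phi_j$ has this rank. It is definable, invariant under $P$ and $H$, and has nowhere dense analytic complement. Put $M^*=\pi(\cG^*)$.

Let $\Sigma$ be a component of a level set of $\Phi_j$ in $\cG^*$. It is a submanifold, and by the choice of $j$ every $\Phi_{j'}$ is constant on it. Write $\exp_u(\xi)$ for the time-one flow of $\omega^{-1}(\xi)$ from $u$. By Cartan's equivalence theorem for analytic coframes, for $u,u'\in\Sigma$ the map $\exp_{u'}\circ\exp_u^{-1}$ preserves $\omega$. It also preserves the $s_{X_i}$, whose Taylor series agree.

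Differentiating in $u'$, each tangent vector of $\Sigma$ extends to a local vector field preserving $\omega$ and the $s_{X_i}$. By (\ref{killing}) this field extends globally, and it is complete as $M$ is closed. Hence $\Sigma$ is an orbit of $H^0$.

The components of the fibres of a definable map are finite in number and form a definable family. This gives (1). Since $H$ acts freely on each level set, it also shows that $H/H^0$ is finite. The stabiliser of $x=\pi(u)$ in $H^0$ is homeomorphic to the definable set $\Sigma\cap\pi^{-1}(x)$. The orbit $\pi(\Sigma)$ is definable, so it is locally closed near one of its points, and by homogeneity near all of them.
\end{lproof}

The following argument is that of \cite[\S3.7]{Gro}, applied to a measurable density.

\begin{lemm}\label{lem:volume}
If $\inf_{h\in H^0}J(h,x)>0$ for almost every $x$, then $H$ preserves a positive analytic density.
\end{lemm}
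\begin{lproof}
Let $K$ be a maximal compact subgroup of $H$, so that $H=KH^0$. The hypothesis does not depend on $\nu$, and by averaging we may take $\nu$ to be $K$-invariant. The function $\rho(x)=\inf_{h\in H^0}J(h,x)\leq1$ satisfies
\begin{equation}\label{rho}
\rho(hx)J(h,x)=\rho(x),\qquad h\in H^0 .
\end{equation}
So $\rho\nu$ is a finite $H^0$-invariant measure with the same null sets as $\nu$.

The orbits in $M^*$ are locally closed, so this measure disintegrates over the orbit space \cite{Eff}. Almost every orbit therefore has a finite invariant measure. A homogeneous space of a connected Lie group is compact if it has a finite invariant measure and its stabiliser has finitely many components \cite{Mos}. A maximal compact subgroup then acts transitively on it \cite{Mon}.

Thus $H^0x=K^0x$ for almost every $x$. By (\ref{rho}), $\rho$ is $K^0$-invariant, so it is constant and positive on almost every $H^0$-orbit. Using (\ref{rho}) again, $J(h,x)=1$ almost everywhere, and hence everywhere. So $H^0$ preserves $\nu$, and so does $H$.
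\end{lproof}

\begin{prop}\label{prop:abelian}
If $A$ is essential, then its Lie algebra has a maximal abelian subalgebra $\mathfrak b$, with connected group $B$, for which $\{x:\inf_{b\in B}J(b,x)=0\}$ has positive measure.
\end{prop}
\begin{proof}
A maximal abelian subalgebra $\mathfrak b$ is its own centraliser. So $B=H^0$, where $H$ is the group fixing a basis of $\mathfrak b$. If the proposition fails, Lemma \ref{lem:volume} shows that every such $B$ preserves a positive analytic density. Then the Jacobians of each one-parameter subgroup of $A$ have a positive lower bound, uniformly on $M$.

The group $A^0$ is the product of a compact subgroup and finitely many one-parameter subgroups \cite{Iwa}. Hence $J$ has a positive lower bound on $A^0\times M$. By Lemma \ref{lem:volume} with $H=A$, the group $A$ is not essential.
\end{proof}

\subsection{Choosing the path}

We now prove Theorem \ref{thm:path}, with $B$ as in Proposition \ref{prop:abelian}. The density $\nu$ is represented by a positive definable function $\delta$ on $\cG$, with
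\begin{equation}\label{delta}
\delta(up)=|\chi(p)|^{-1}\delta(u),\qquad J(h,\pi(u))=\delta(hu)/\delta(u).
\end{equation}
By Lemma \ref{lem:orbits}, the set of $x\in M^*$ with $\inf_BJ(b,x)=0$ is definable. Having positive measure, it contains a compact box $\Omega$ with an analytic section $s$ of $\cG$. Definable choice gives a definable map
\[
\hat c(x,t)=b(x,t)\,s(x),\qquad x\in\Omega,\ t\geq1,
\]
with $b(x,t)\in B$ and $J(b(x,t),x)<1/t$. Put $c(x,t)=b(x,t)x$.

By cell decomposition we can shrink $\Omega$ and restrict to $t\geq t_0$ so that $\hat c$ is $C^1$, the map $c$ takes values in one coordinate box, and each first partial derivative of each coordinate of $c$ has constant sign. The map $b$ is then $C^1$, since $B$ acts freely and properly on $\cG$. The coordinates of $c$ are bounded and monotone in $t$, so each curve $c(x,\cdot)$ has finite length.

These coordinates are also monotone in each coordinate of $x$. Hence $\int_\Omega|\partial_xc(x,t)|\,dx$ is bounded independently of $t$. By Fatou's lemma there is an interior point $x$ with $\liminf_t|\partial_xc(x,t)|<\infty$. A definable function of $t$ is eventually monotone, so $\partial_xc(x,t)$ is bounded. Fix this $x$, put $b(t)=b(x,t)$ for $t\geq t_0$, and extend the path back to $b(0)=1$. Properties (1) and (2) hold.

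Let $O=\{X(x):X\in\mathfrak b\}\subset T_x$. As $B$ is abelian,
\[
d_xb(t)\,X(x)=X(b(t)x),\qquad X\in\mathfrak b .
\]
So $d_xb(t)$ is bounded on $O$, and maps $O$ onto the tangent space of the orbit at $b(t)x$. The difference $\partial_xc-d_xb(t)$ takes its values in that tangent space.

Define $\Theta(t)$ to be $d_xb(t)$ on $O$ and $\partial_xc(x,t)$ on a fixed complement of $O$. It is bounded. Moreover $d_xb(t)^{-1}\Theta(t)$ acts as the identity on $O$ and on $T_x/O$, and such maps form a unipotent group. This proves (3), and Theorem \ref{thm:path}.

\section{Collapsing paths: a weight filtration}\label{sec:weight}

Let $Z\in\g$ have $\ad Z$ diagonalisable over $\R$. For a $G$-module $\W$, let $\W^{\leq c}$ be the sum of the eigenspaces of $Z$ with eigenvalue at most $c$. Define $\W^{<c}$, $\W^{c}$ and $\W^{>c}$ similarly. Let $\wt(v)$ be the largest eigenvalue occurring in $v$, with $\wt(0)=-\infty$. Then $\wt(v\otimes v')=\wt(v)+\wt(v')$, and $G$-homomorphisms do not increase $\wt$.

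For this section and the next, assume that the geometry is minimal and that $A$ is essential. Take $B$, $x$ and $b(t)$ from Theorem \ref{thm:path}, and fix $u\in\pi^{-1}(x)$.

\begin{theo}\label{thm:weight}
There are a real number $m$ and a non-zero $Z\in\g$, with $\ad Z$ diagonalisable over $\R$, such that:
\begin{enumerate}
\item $\wt f(u)\leq wm$ for every $G$-module $\W$ and every $B$-invariant analytic section $f$ of $\W[w]$;
\item $V=V^{\leq m}$;
\item $\wt(e)=m$.
\end{enumerate}
\end{theo}

Since $b(t)x$ has finite length, it has a lift $u_0(t)$ starting at $u$ which stays in a compact subset of $\cG$ and has $\int|\omega(\dot u_0)|\,dt<\infty$. Write
\[
b(t)u=u_0(t)p(t),\qquad p(t)\in P^0 .
\]
Let $l(t)$ and $d(t)$ be the developments of $b(t)u$ and $u_0(t)$. Then $l(t)=d(t)p(t)$, and $d(t)$ stays in a compact subset of $G$.

Put $m(t)=\log\chi(p(t))$. By (\ref{delta}), $m(t)\to+\infty$. If $f$ is a $B$-invariant section of $\W[w]$, then $f(u_0(t))=\chi(p(t))^{-w}p(t)f(u)$, and the left side is bounded. Therefore
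\begin{equation}\label{bounded}
\exp(-w\,m(t))\;l(t)f(u)\quad\text{is bounded.}
\end{equation}

\begin{lemm}\label{lem:kostant}
The path $l(t)$ lies in a real algebraic subgroup $L\subset\Aut(\g)$ on whose Lie algebra $\mathfrak l$ the maps $\Ad l(t)$ are bounded.
\end{lemm}
\begin{lproof}
Let $\mathsf E\subset\mathrm{End}(\g)$ be the associative algebra generated by $1$ and the elements $\ad s_X(u)$, for $X\in\mathfrak b$. Let $L=\mathsf E\cap\Aut(\g)$. This is an algebraic group, and $\ad\mathfrak l\subset\mathsf E$.

As $B$ is abelian, the sections $s_X$ are $B$-invariant. With $X(t)=\dot b\,b^{-1}\in\mathfrak b$, we get
\[
l^{-1}\dot l=s_{X(t)}(b(t)u)=s_{X(t)}(u).
\]
So $l(t)\in L$. By (\ref{bounded}) applied to $s_X$, conjugation by $l(t)$ is bounded on the generators of $\mathsf E$. It is then bounded on $\mathsf E$, which is spanned by finitely many words in them.
\end{lproof}

Take a Levi decomposition $L^0=S\ltimes U$, with $S$ reductive and $U$ unipotent. Write $S=S_1\exp\mathfrak z$, where $\mathfrak z$ is the split part of the centre, and $S_1$ is the product of the semisimple part with the compact central torus. The group $R=\exp(\mathfrak z)U$ is triangularisable over $\R$ in every $G$-module.

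For integers $k$ write $m_k=m(k)$, $p_k=p(k)$ and
\[
l(k)=g_kr_k,\qquad g_k\in S_1,\quad r_k\in\exp(Z_k)U,\quad Z_k\in\mathfrak z .
\]
On $\mathfrak l/\mathfrak u$ the element $l(k)$ acts as $\Ad g_k$. These maps are bounded and have determinant one. The adjoint representation of $S_1$ has compact kernel and closed image, so the $g_k$ stay in a compact set. Thus (\ref{bounded}) and the bound of Lemma \ref{lem:kostant} hold with $r_k$ in place of $l(k)$.

The numbers $|Z_k|+m_k$ tend to infinity. Passing to a subsequence, we define
\[
(Z,m)=\lim_k\frac{(Z_k,m_k)}{|Z_k|+m_k}\neq(0,0).
\]

\begin{lemm}
Property (1) of Theorem \ref{thm:weight} holds.
\end{lemm}
\begin{lproof}
In any $R$-module occurring here, the diagonal entries of $r_k$ are $\exp\lambda(Z_k)$, where $\lambda$ runs over the weights of $\mathfrak z$. On $\mathfrak l$ they are bounded, so $\lambda(Z)\leq0$ there. Hence $\mathfrak l\subset\g^{\leq0}$, and $R$ preserves every $\W^{\leq c}$.

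Suppose $f(u)$ has non-zero image in $\W/\W^{\leq wm}$. Choose a complete $R$-invariant flag in this quotient, and consider the class of $f(u)$ in the one-dimensional subquotient where it first appears. The map $\exp(-wm_k)r_k$ multiplies this class by $\exp(\lambda(Z_k)-wm_k)$, for a weight with $\lambda(Z)>wm$. This factor tends to infinity, contradicting (\ref{bounded}).
\end{lproof}

\begin{lemm}
$V=V^{\leq m}$.
\end{lemm}
\begin{lproof}
Otherwise $(V^*)^{<-m}$ is a non-zero $R$-module, and contains an eigenvector $\phi$ of $R$. Its weight has $\lambda(Z)<-m$, so $\exp(m_k)r_k\phi\to0$. Since $p_k=d(k)^{-1}g_kr_k$, we have
\begin{equation}\label{tozero}
\chi(p_k)\,p_k\phi\to0 .
\end{equation}
As $e$ generates $V$, there is a least $j\geq0$ for which the multilinear form
\[
\alpha(\xi_1,\ldots,\xi_j)=\phi(\xi_1\cdots\xi_j\,e)
\]
is non-zero. By the choice of $j$, it is symmetric and vanishes when an argument lies in $\p$. So $\alpha\in S^j(\g/\p)^*$. The form of degree $j$ attached in the same way to $\chi(p)p\phi$ is $p\alpha$. Hence (\ref{tozero}) gives $p_k\alpha\to0$.

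The action of $p_k$ on $\g/\p$ is the matrix of $d_xb(k)$ in the frames $u$ and $u_0(k)$. By Theorem \ref{thm:path} it equals $\Theta_kN_k$, with $\Theta_k$ bounded and $N_k$ in a fixed unipotent group. Then
\[
N_k\alpha=(p_k\alpha)\circ\Theta_k\to0 .
\]
This is impossible: in a triangular basis, a unipotent group leaves the last non-zero coordinate of a vector unchanged.
\end{lproof}

In particular $\wt(e)\leq m$. The opposite inequality is where the curvature enters. By Proposition \ref{prop:tau} and property (1),
\begin{equation}\label{etop}
\wt\tau_0(u)\ \leq\ j\wt(e)+\wt\tau_j(u)\ \leq\ j\big(\wt(e)-m\big)-am
\end{equation}
for all $j$. Since $\tau_0(u)\neq0$, this forces $\wt(e)\geq m$, which proves (3). If $Z$ were zero, then $m=\wt(e)$ would be zero too, contrary to $(Z,m)\neq(0,0)$. This completes the proof of Theorem \ref{thm:weight}.

\section{Parabolic holonomy: foliations}\label{sec:hol}

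Put $\q=\g^{\leq0}$ and $\n=\g^{<0}$. Since $Z\neq0$, the algebra $\q$ is a proper parabolic subalgebra, with nilradical $\n$. We show that it gives the bundle $\mathcal Q$ of Theorem \ref{main}.

\begin{lemm}\label{lem:trans}
Suppose $V=V^{\leq m}$ and $\wt(e)=m$. Let $e_m$ be the component of $e$ in $V^m$, and $\p_\infty$ the stabiliser of the line it spans. Then $\p_\infty$ is a conjugate of $\p$ containing $Z$ and $\g^{>0}$. Moreover
\[
\q+\p=\g,\qquad \dim\g/(\n+\p)=\dim\g^0/(\g^0\cap\p_\infty).
\]
\end{lemm}
\begin{lproof}
The line $[e_m]$ is the limit of $\exp(tZ)[e]$ as $t\to+\infty$. The orbit of $[e]$ is a compact flag manifold, so $[e_m]$ lies in it, and $\p_\infty=\lim\Ad(\exp tZ)\p$. Thus $\p_\infty$ is the associated graded of $\p$ for the filtration $\g^{\leq c}$.

It contains $Z$, because $e_m$ is an eigenvector. It contains $\g^{>0}$, because $m$ is the largest eigenvalue on $V$. The associated graded spaces of $\q+\p$ and $\n+\p$ are $\q+\p_\infty$ and $\n+\p_\infty$, and both formulas follow.
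\end{lproof}

\begin{prop}\label{prop:parallel}
For each $G$-module $\W$, the filtration $\W^{\leq c}$ in the frame $u$ extends to a parallel filtration of the associated Tractor bundle over $M$. For these filtrations, every $B$-invariant analytic section $f$ of $\W$ has $\wt f\leq0$ everywhere.
\end{prop}
\begin{proof}
By Lemma \ref{lem:trans} there is a complement $\mathfrak c\subset\q$ of $\p$ in $\g$. The points $v(\xi)=\exp_u(\xi)$, for small $\xi\in\mathfrak c$, form a section of $\cG$ near $x$. For $f$ as in the statement,
\[
f(v(\xi))=\sum_j\frac1{j!}(D^jf)(u)(\xi,\ldots,\xi).
\]
Each $D^jf$ is a $B$-invariant section of a $G$-module, so $\wt(D^jf)(u)\leq0$. Also $\wt(\xi)\leq0$. Hence
\begin{equation}\label{local}
f(v(\xi))\in\W^{\leq0}\quad\text{for small }\xi\in\mathfrak c .
\end{equation}
In particular $\kappa(v(\xi))$ maps $\q\times\q$ into $\q$.

For $\xi,\eta\in\mathfrak c$ let $y(t)=\omega\big(\partial_s|_{s=0}\,v(t\xi+ts\eta)\big)$. The structure equation gives the linear system
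\[
\dot y=\eta-[\xi,y]+\kappa(\xi,y),\qquad y(0)=0,
\]
with $\kappa$ evaluated at $v(t\xi)$. Its solution stays in $\q$. So $v^*\omega$, which is the connection form of $\onab$ in this gauge, takes values in $\q$.

The constant subspaces $\W^{\leq c}$ therefore define parallel subbundles near $x$. These extend over $M$, as $M$ is simply connected and $\onab$ is analytic. The last claim follows from (\ref{local}) by analytic continuation.
\end{proof}

In each frame of $\cG$, the parallel filtrations are those of some conjugate of $Z$. From now on $\wt$, $\q$ and $\n$ refer to this conjugate. Let $\mathcal N\subset\mathcal Q\subset\cA$ be the parallel bundles with fibres $\n\subset\q$, and let $\cF\subset T$ be the image of $\mathcal N$.

\begin{prop}\label{prop:everywhere}
At every point $\wt(e)=m$, and $\mathcal Q$ projects onto $T$. The distribution $\cF$ has constant rank and is integrable.
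\end{prop}
\begin{proof}
We have $V=V^{\leq m}$ in every frame. So the condition $\wt(e)=m$ is open, and it holds near $x$. The product $\tau_j\otimes e^{\otimes(a+j)}$ is an invariant section of a $G$-module. By Proposition \ref{prop:parallel} we get
\[
\wt\tau_j\leq-(a+j)m
\]
near $x$, and by analyticity on all of $M$. Since $\tau_0$ is nowhere zero, inequality (\ref{etop}) now gives $\wt(e)=m$ at every point.

Thus Lemma \ref{lem:trans} applies in every frame, and $\mathcal Q$ projects onto $T$. Locally the conjugate of $Z$ can be chosen continuously. Then $e_m$ is continuous and non-zero, so $\p_\infty$ is a continuous family of graded subspaces. Its graded dimensions are locally constant, and by Lemma \ref{lem:trans} so is the rank of $\cF$.

Let $X,X'$ be the $P$-invariant vector fields on $\cG$ corresponding to sections $s,s'$ of $\mathcal N$. Then
\[
\omega([X,X'])=\onab_ss'-\onab_{s'}s-[s,s']-\kappa(s,s').
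\]
All four terms lie in $\mathcal N$, because $\mathcal N$ is a parallel bundle of subalgebras and $\wt\kappa\leq0$. Hence $\cF$ is integrable.
\end{proof}

\begin{prop}
The foliation $\cF$ has dimension at least one and codimension at least two.
\end{prop}
\begin{proof}
If $\cF=0$, then $\n\subset\p$, so $\p_\infty$ contains both $\g^{<0}$ and $\g^{>0}$. These generate a non-zero ideal of $\g$, and no conjugate of $\p$ contains such an ideal.

By Haefliger's theorem \cite{Hae}, a closed simply connected manifold has no analytic foliation of codimension one.

It remains to exclude $\cF=T$. In that case $\g^0+\g^{>0}\subset\p_\infty$. So $V$ is generated from $e_m$ by $\n$, and $V/V^{<m}$ is a line. Since $\g=\n+\p$ and $\wt\kappa\leq0$, the curvature takes its values in $\n$. The Tractor connection is therefore flat on the line bundle $V/V^{<m}$.

The group $B$ preserves the parallel filtrations. Indeed, for $X\in\mathfrak b$ and $u'\in\cG$, the path $\exp(tX)u'$ has development $\exp(t\,s_X(u'))$, and $s_X(u')\in\q$ by Proposition \ref{prop:parallel}. So the filtration is the same in all frames along this path.

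As $\wt(e)=m$ everywhere, $e$ gives a $B$-equivariant isomorphism from $\wedge^nT^*$ to this flat line bundle. Hence $M$ has a parallel volume form, which each element of $B$ multiplies by a constant. The constant is one, since the total volume is finite. This contradicts $J(b(t),x)\to0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Irreducible holonomy: invariant scales}\label{sec:classical}

For each geometry of Table \ref{tab}, $\g$ is simple and has an irreducible standard representation $\mathbb T$ over $\mathbb K=\R$, $\mathbb C$ or $\mathbb H$. The parabolic $\p$ is maximal. It is the stabiliser of a $\mathbb K$-line $\ell$, which is null in the last three rows. We use the normal Cartan connection, which is analytic when the structure is and is preserved by all its automorphisms.

\begin{prop}\label{prop:table}
If one of these geometries is not flat and its automorphism group is essential, then its holonomy algebra and the foliation $\cF$ are as in Table \ref{tab}.
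\end{prop}
\begin{proof}
The geometry is minimal, so the holonomy algebra lies in $\q$. Let $\mathbb T^{\rm top}$ be the eigenspace of $Z$ for its largest eigenvalue, and let $r+1$ be its dimension over $\mathbb K$.

The algebra $\p_\infty$ is the stabiliser of $\ell_\infty=\lim\exp(tZ)\ell$. Its subalgebra $\g^{>0}$ acts nilpotently, so it kills $\ell_\infty$. By irreducibility, $\ell_\infty\subset\mathbb T^{\rm top}$. The centraliser $\g^0$ induces all of $\mathfrak{sl}(r+1,\mathbb K)$ on $\mathbb T^{\rm top}$. By Lemma \ref{lem:trans}, the codimension of $\cF$ is therefore $\dim\mathbb{KP}^r=r\dim_\R\mathbb K$. This number is at least two.

In the first three rows, $\q$ preserves the sum of the other eigenspaces of $Z$. This sum has codimension $r+1$, and it is non-zero because $Z\neq0$. In the last three rows, $\q$ preserves the eigenspace for the smallest eigenvalue. This is totally null and dual to $\mathbb T^{\rm top}$.
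\end{proof}

Corollaries \ref{cor:conf} and \ref{cor:proj} follow. In the projective case, the parallel subbundle of Proposition \ref{prop:table} nowhere contains $\ell$, since $\ell_\infty\subset\mathbb T^{\rm top}$ in every frame. Its projection to $T$ is $\cF$. So $\cF$ is the foliation with Ricci-flat leaves of \cite[\S6]{Arm1}, and the singular set that has to be removed there is empty.

In Lorentzian signature the Tractor metric has no totally null subspace of dimension three. The flat case does not occur either, since the universal cover of the model is not compact. Corollary \ref{cor:conf} thus gives an invariant metric, and D'Ambra's theorem \cite{DA} makes the conformal group compact. This is the theorem of Melnick and Pecastaing \cite{MP}.

In general, once an analytic density is preserved, Gromov's theorem on unimodular rigid structures \cite[3.7.A]{Gro} applies, and gives the following.

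\begin{cor}
The automorphism group of a closed, simply connected, analytic conformal or projective manifold with irreducible Tractor holonomy is a compact extension of a connected abelian group. In particular no connected simple Lie group of non-compact type acts non-trivially on it by automorphisms.
\end{cor}

The hypothesis on the holonomy cannot be dropped. A twisted Hopf manifold shows this.

\begin{prop}
For $k\geq2$, the manifold $S^3\times S^k$ has a non-flat analytic projective structure on which $SL(k+1,\R)$ acts with no invariant density.
\end{prop}
\begin{proof}
Let $M$ be the quotient of $S^3\times(\R^{k+1}\setminus0)$ by the action
\[
t\cdot(z,v)=(\exp(it)z,\exp(t)v)
\]
of $\R$. It is diffeomorphic to $S^3\times S^k$ and fibres over $S^2$. Over a small disc it is the quotient, by a constant dilation, of a trivial vector bundle with the zero section removed. The transition maps are multiplications by $\exp(\pm\theta)$, where $\theta$ is a real lift of a transition angle of the Hopf bundle. The local connection forms of the Hopf bundle, multiplied by the identity, give linear connections on these vector bundles that are compatible with the transition maps.

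The tangent bundle of each total space is the sum of a horizontal and a vertical part. Give these the pull-backs of the round connection of $S^2$ and of the bundle connection, and remove the torsion. The result is an analytic connection on $M$, invariant under $SL(k+1,\R)$.

The projection $M\to S^k$ is equivariant, and $S^k$ has no finite invariant measure, so $M$ has no invariant density. The structure is not flat, since a closed simply connected flat projective manifold is a sphere.
\end{proof}

\begin{rem}
Analyticity and finiteness of the fundamental group are both used in Lemma \ref{lem:orbits} and in Section \ref{sec:hol}. Nothing is claimed here without them, and in particular the general Lorentzian Lichnerowicz conjecture is not settled. When the holonomy does reduce, Theorem \ref{main} also leaves open whether the group preserves a Weyl structure that is not exact, as it does in the example above.
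\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{Alt} J.~Alt, Essential parabolic structures and their infinitesimal automorphisms, \emph{SIGMA} 7 (2011), 039.
\bibitem{Arm1} S.~Armstrong, Projective holonomy I: principles and properties, \emph{Ann. Global Anal. Geom.} 33 (2008).
\bibitem{Arm2} S.~Armstrong, Projective holonomy II: cones and complete classifications, \emph{Ann. Global Anal. Geom.} 33 (2008).
\bibitem{BFM} U.~Bader, C.~Frances and K.~Melnick, An embedding theorem for automorphism groups of Cartan geometries, \emph{Geom. Funct. Anal.} 19 (2009).
\bibitem{BEG} T.N.~Bailey, M.G.~Eastwood and A.R.~Gover, Thomas's structure bundle for conformal, projective and related structures, \emph{Rocky Mountain J. Math.} 24 (1994).
\bibitem{Cap1} A.~\v Cap, Correspondence spaces and twistor spaces for parabolic geometries, \emph{J. Reine Angew. Math.} 582 (2005).
\bibitem{Cap2} A.~\v Cap, Infinitesimal automorphisms and deformations of parabolic geometries, \emph{J. Eur. Math. Soc.} 10 (2008).
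\bibitem{CGH} A.~\v Cap, A.R.~Gover and M.~Hammerl, Holonomy reductions of Cartan geometries and curved orbit decompositions, \emph{Duke Math. J.} 163 (2014).
\bibitem{CM} A.~\v Cap and K.~Melnick, Essential Killing fields of parabolic geometries, arXiv:1208.5510.
\bibitem{CS} A.~\v Cap and J.~Slov\'ak, \emph{Parabolic Geometries I}, Amer. Math. Soc., 2009.
\bibitem{CSo} A.~\v Cap and V.~Sou\v cek, Curved Casimir operators and the BGG machinery, \emph{SIGMA} 3 (2007), 111.
\bibitem{CCM} J.S.~Case, S.N.~Curry and V.S.~Matveev, On the Lichnerowicz conjecture for CR manifolds with mixed signature, \emph{C. R. Math.} 356 (2018).
\bibitem{DA} G.~D'Ambra, Isometry groups of Lorentz manifolds, \emph{Invent. Math.} 92 (1988).
\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.
\bibitem{vdDM} L.~van den Dries and C.~Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996).
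\bibitem{Eff} E.G.~Effros, Transformation groups and $C^*$-algebras, \emph{Ann. of Math.} 81 (1965).
\bibitem{Eri} J.W.~Erickson, Higher rank parabolic geometries with essential automorphisms and nonvanishing curvature, arXiv:2202.08881.
\bibitem{Fr1} C.~Frances, Sur le groupe d'automorphismes des g\'eom\'etries paraboliques de rang 1, \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).
\bibitem{Fr2} C.~Frances, D\'eg\'en\'erescence locale des transformations conformes pseudo-riemanniennes, \emph{Ann. Inst. Fourier} 62 (2012).
\bibitem{Fr3} C.~Frances, About pseudo-Riemannian Lichnerowicz conjecture, \emph{Transform. Groups} 20 (2015).
\bibitem{Gro} M.~Gromov, Rigid transformations groups, in \emph{G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Hermann, 1988.
\bibitem{Hae} A.~Haefliger, Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"{\i}des, \emph{Comment. Math. Helv.} 32 (1958).
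\bibitem{Iwa} K.~Iwasawa, On some types of topological groups, \emph{Ann. of Math.} 50 (1949).
\bibitem{Kob} S.~Kobayashi, \emph{Transformation Groups in Differential Geometry}, Springer, 1972.
\bibitem{KN} S.~Kobayashi and K.~Nomizu, \emph{Foundations of Differential Geometry I}, Interscience, 1963.
\bibitem{Kos} B.~Kostant, Holonomy and the Lie algebra of infinitesimal motions of a Riemannian manifold, \emph{Trans. Amer. Math. Soc.} 80 (1955).
\bibitem{Fer} J.~Lelong-Ferrand, Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, \emph{Acad. Roy. Belg. Cl. Sci. M\'em.} 39 (1971).
\bibitem{Mat} V.S.~Matveev, Proof of the projective Lichnerowicz--Obata conjecture, \emph{J. Differential Geom.} 75 (2007).
\bibitem{MelF} K.~Melnick, A Frobenius theorem for Cartan geometries, with applications, \emph{Enseign. Math.} 57 (2011).
\bibitem{MelS} K.~Melnick, Rigidity of transformation groups in differential geometry, arXiv:2009.13937.
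\bibitem{MP} K.~Melnick and V.~Pecastaing, The conformal group of a compact simply connected Lorentzian manifold, \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem{Mon} D.~Montgomery, Simply connected homogeneous spaces, \emph{Proc. Amer. Math. Soc.} 1 (1950).
\bibitem{Mos} G.D.~Mostow, Homogeneous spaces with finite invariant measure, \emph{Ann. of Math.} 75 (1962).
\bibitem{NO} T.~Nagano and T.~Ochiai, On compact Riemannian manifolds admitting essential projective transformations, \emph{J. Fac. Sci. Univ. Tokyo} 33 (1986).
\bibitem{Oba} M.~Obata, The conjectures on conformal transformations of Riemannian manifolds, \emph{J. Differential Geom.} 6 (1971).
\bibitem{Sch} R.~Schoen, On the conformal and CR automorphism groups, \emph{Geom. Funct. Anal.} 5 (1995).
\bibitem{Zeg} A.~Zeghib, Isometry groups and geodesic foliations of Lorentz manifolds I, II, \emph{Geom. Funct. Anal.} 9 (1999).
\end{thebibliography}

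\end{document}
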